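# Ill-posedness for quasilinear wave equations inside domains: failure of the Smith–Tataru theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Smith and Tataru, quasilinear wave equations on $\mathbb R^d$ are locally well-posed in $H^s$ for $s>7/4$ when $d=2$, and for $s>2$ when $d=3$. We prove that this is false for the Dirichlet problem in every domain with smooth non-empty boundary. For an interval of exponents above these thresholds there is norm inflation at the origin, and for the equation $\partial_t^2u=\Delta p(u)$ there are small data without any $H^s$ solution. The solutions we construct create their own whispering gallery and refocus a short pulse at each of its many reflections.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be an open set with smooth boundary. Let $u\mapsto g(u)$ be a smooth family of Lorentzian inner products on $\mathbb R^{1+d}$, with $g(0)=dt^2-|dx|^2$. We study the problem
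$$\Box_{g(u)}u=0\ \text{ in }\Omega,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad u|_{\partial\Omega}=0. \tag{1.1}$$

When $\Omega=\mathbb R^d$, energy estimates give local well-posedness in $H^s\times H^{s-1}$ for $s>d/2+1$. Dispersion allows one to go lower. After works of Bahouri–Chemin [BC], Tataru [Ta] and Klainerman–Rodnianski [KR], Smith and Tataru [ST] reached
$$s>s_d:=\frac{d+5}{4},\qquad s_2=\frac74,\quad s_3=2 .$$
Wang [Wa] gave another proof for $d=3$. These exponents cannot be lowered: see Lindblad [Li] and An–Chen–Yin [ACY].

With a boundary, the linear theory depends on the geometry. Strichartz estimates hold without loss outside a strictly convex obstacle [SS2]. Inside a strictly convex domain, rays that glide along the boundary produce caustics. Ivanovici, Lascar, Lebeau and Planchon [ILP, ILLP] determined the resulting loss of dispersion, and some Strichartz estimates fail [Iv]. Enough of them survive in general domains to treat the energy critical semilinear equation [BLP, BSS]. Recently Avadanei [Av] used gallery waves to disprove Strichartz estimates for the linearized Euler equations in a physical vacuum.

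These counterexamples are linear. They leave open whether a boundary changes the regularity needed to solve a quasilinear equation. We show that it does, whatever its shape. Put $h=g'(0)$. Our only assumption is the following.

**(H)** There are $x_*\in\partial\Omega$ and a unit vector $e$, tangent to $\partial\Omega$ at $x_*$, such that $L_*=(1,e)$ satisfies $h(L_*,L_*)\neq0$.

If $\partial\Omega$ is compact and non-empty, every direction is tangent to it somewhere. In that case (H) just says that the null condition fails.

**Theorem 1.1.** *There is an absolute constant $\delta>0$ with the following property. Assume (H), and let $s_d<s<s_d+\delta$. For every $\epsilon>0$ there exist $T\in(0,\epsilon)$ and a solution $u\in C^\infty([0,T]\times\overline\Omega)$ of (1.1), supported in $\{|x-x_*|<\epsilon\}$, such that $|u|<\epsilon$ and*
$$\|u_0\|_{H^s(\Omega)}+\|u_1\|_{H^{s-1}(\Omega)}<\epsilon,\qquad \|u(T)\|_{H^s(\Omega)}>1/\epsilon .$$
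*If $\Omega$ is bounded, then for a suitable choice of $x_*$ one may take $u_0,u_1\in C_0^\infty(\Omega)$.*

A basic example is the equation of nonlinear acoustics
$$\partial_t^2u=\Delta p(u),\qquad p(0)=0,\quad p'(0)=1,\quad p''(0)\ne0, \tag{1.2}$$
with $p$ smooth. It has the form (1.1), with $g(u)$ conformal to $p'(u)dt^2-|dx|^2$, and (H) holds at every boundary point. Here existence itself fails.

**Theorem 1.2.** *Let $\partial\Omega\ne\varnothing$ and $s_d<s<s_d+\delta$. There are arbitrarily small, compactly supported data in $H^s\times H^{s-1}$ such that, for every $T>0$, equation (1.2) has no distributional solution with these data and with*
$$u\in L^\infty(0,T;H^s\cap H^1_0),\qquad \partial_tu\in L^\infty(0,T;L^2).$$
*The data vanish on $\partial\Omega$. Away from one boundary point, they are smooth and satisfy all compatibility conditions.*

**Remark 1.3.** Both theorems apply to the half-space and to the exterior of a ball, where the linear equation satisfies the Euclidean Strichartz estimates. We do not compute $\delta$, which our proof makes very small, and we do not determine the optimal exponent for (1.1). The Neumann problem is not treated.

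Let us explain the mechanism, with $\nu=(d-1)/2$. A pulse of amplitude and wavelength $1/\lambda$ steepens in unit time. If its width is $\mathsf w$, its $H^s$ norm is $\lambda^{s-3/2}\mathsf w^{\nu}$. In free space, diffraction forces $\mathsf w\gtrsim\lambda^{-1/2}$, and this is the origin of $s_d$.

At a Dirichlet boundary, the curvature seen by the rays of $g(u)$ involves the normal derivative of $u$. For $s<d/2+1$, that derivative can be prescribed at many points at no cost in $H^s$. We use this freedom to make the boundary strictly convex, and then to place a lens at each of the $N$ reflections of an almost gliding ray. The pulse keeps the width $(\lambda N)^{-1/2}$, so its norm drops to $\lambda^{s-s_d}N^{-\nu/2}$. Finally we take $N$ to be a small power of $\lambda$.

Confinement alone is not enough. The pulse changes sign at each reflection and acquires a phase at each focus, and both effects tend to cancel the steepening. The lenses are designed to defeat these cancellations.

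Trapping a beam with a rough metric goes back to Smith and Sogge [SS1]; here the metric has to be produced by the equation. Sequences of lenses are classical in optics [KL]. The profile equation and its low frequency cut-off follow the theory of diffractive pulses of Alterman and Rauch [AR]. For reflected pulses, see also [CW].

The paper is organized as follows.

- Section 2 states a stability result and recalls the geometry of broken null geodesics.
- Section 3 constructs a solution, small in $H^s$, which carries a ray with prescribed Jacobi fields.
- Section 4 chooses these fields so that the profile of the pulse approximately solves Burgers' equation.
- Sections 5 and 6 prove Theorems 1.1 and 1.2.
- The appendix proves the stability result.

The large parameter $N$ is always chosen last. In an expression $N^C$, the exponent is an absolute constant which may change from line to line, and fixed multiplicative constants are absorbed into the power. Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ never depend on $N$.

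## 2. Stability and broken rays

We write $y=(t,x)$, $\partial=\partial_y$ and $\Sigma=\mathbb R\times\partial\Omega$. The distance to the boundary is $\varrho$, and the inner normal is $\mathsf n$. With $A^{\alpha\beta}(u)=\int_0^u|\det g|^{1/2}g^{\alpha\beta}$, the equation and its linearization at $v$ are
$$\mathcal P(u):=\partial_\alpha\partial_\beta A^{\alpha\beta}(u)=0,\qquad \mathcal P_vw:=\partial_\alpha\partial_\beta\big(A'(v)^{\alpha\beta}w\big).$$
All solutions in Sections 2–5 are uniformly small and are supported near $x_*$. By finite speed of propagation, we may assume that $\Omega$ is bounded. We use the classical local theory [ShT]: smooth compatible data give a unique smooth solution, which can be continued as long as $|u|$ stays small and its derivatives up to a fixed order stay bounded in $L^2(\Omega)$.

### 2.1. Approximate solutions

Given $\Lambda\ge1$, set $\mathsf D=\Lambda^{-1}\partial$ and $\|f\|_{m,p}=\sum_{|\alpha|\le m}\|\mathsf D^\alpha f(t)\|_{L^p(\Omega)}$.

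**Proposition 2.1.** *Let $m\ge60$ be even. There is $\eta>0$ such that the following holds for all $M>0$, all $T\le1$ and all sufficiently large $\Lambda$. Let $u_a\in C^\infty([0,T]\times\overline\Omega)$ vanish on $\Sigma$ and have compatible Cauchy data. Assume that $|u_a|\le\eta$ and*
$$|\partial^\alpha u_a|\le b(t)\Lambda^{|\alpha|-1}\quad(1\le|\alpha|\le m+1),\qquad \int_0^Tb\le M,\qquad b\le\Lambda^{1/200}.$$
*Assume also that $\mathcal P(u_a)=F_*+\partial_\alpha F^\alpha$, with*
$$\mathcal E:=\|F^0(0)\|_{L^2}+\int_0^T\Big(\|F_*\|_{m,2}+\sum_\alpha\|F^\alpha\|_{m,2}\Big)dt\le\Lambda^{-s_d-0.28}.$$
*Then the solution $u$ with the same data as $u_a$ is smooth on $[0,T]$, and $\phi=u-u_a$ satisfies*
$$\sup_t\|\phi\|_{m,2}\lesssim\mathcal E,\qquad\int_0^T\|\phi\|_{m/2+1,\infty}\,dt\lesssim\Lambda^{s_d-0.73}\mathcal E. \tag{2.1}$$

The proof is given in the appendix.

### 2.2. Null coordinates

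Let $v$ be a smooth solution. Since $v=0$ on $\Sigma$, null geodesics of $g(v)$ reflect by the Euclidean law. Let $\gamma(r)$, $0=r_0\le r\le r_{J+1}$, be an affinely parametrized broken null geodesic, with transversal reflections at $y_j=\gamma(r_j)$, $1\le j\le J$. Its tangent $L$ has one-sided values $L_\pm=L^\top\pm n_j\mathsf n$ at $y_j$, with $n_j>0$. We carry orthonormal spacelike vectors $E_1,\dots,E_{d-1}\perp L$ along $\gamma$, by parallel transport and mirror reflection.

On each segment, complete these vectors to a parallel null frame with a vector $\underline L$. The null Fermi coordinates are given by $(r,\sigma,z)\mapsto\exp_{\gamma(r)}(\sigma\underline L+z^aE_a)$; see [BFW]. On $\gamma$ the Christoffel symbols vanish, $d\sigma=g(L,\cdot)$ and $dz^a=-g(E_a,\cdot)$.

Give $r,z,\sigma$ the weights $0,1,2$. Their differentials get the same weights, and the corresponding derivatives get the opposite ones. Let $O_k$ denote terms of weight at least $k$. Then
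$$g(v)=2\,dr\,d\sigma-|dz|^2+K(r)(z,z)\,dr^2+O_3, \tag{2.2}$$
where $K$ is the curvature matrix in the Jacobi equation.

Write $v_{XY}=X^\alpha Y^\beta\partial_\alpha\partial_\beta v$ in Cartesian coordinates, and $g'=g'(v)$. The formula for the curvature tensor gives $K=\mathsf K[v]+O(|\partial v|^2)$, where
$$2\mathsf K_{ab}[v]=g'(L,L)v_{E_aE_b}+g'(E_a,E_b)v_{LL}-g'(L,E_a)v_{LE_b}-g'(L,E_b)v_{LE_a}. \tag{2.3}$$
This expression vanishes if $E_a$ is replaced by $L$, so its trace is its contraction with $-g^{-1}$. The equation gives $g^{\alpha\beta}\partial_\alpha\partial_\beta v=O(|\partial v|^2)$, and we obtain
$$\operatorname{tr}K=\frac{d}{dr}(Xv)+O(|\partial v|^2),\qquad X^\beta=g^{\alpha\beta}g'_{\alpha\kappa}L^\kappa-\tfrac12g^{\alpha\kappa}g'_{\alpha\kappa}L^\beta. \tag{2.4}$$

For $Y$ tangent to $\Sigma$, the Hessian of $\varrho$ with respect to $g(v)$ is
$$\operatorname{Hess}\varrho(Y,Y)=\varrho_{YY}-\tfrac12(\partial_{\mathsf n}v)\,h(Y,Y). \tag{2.5}$$
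At $y_j$, let $Y_a=E_a^+-n_j^{-1}(E_a^+\varrho)L_+$, which is tangent to $\Sigma$. Define the *lens matrix*
$$(B_j)_{ab}=-2n_j\operatorname{Hess}\varrho(Y_a,Y_b). \tag{2.6}$$

**Lemma 2.2.** *On $\Sigma$ near $y_j$, the incoming and outgoing coordinates satisfy*
$$z_+=z_-+O_2,\qquad \sigma_+=\sigma_--\tfrac12B_j(z_-,z_-)+O_3 .$$

*Proof.* Both $(\sigma_\pm,z_\pm)$ are coordinate systems on $\Sigma$, and their differentials agree on $T_{y_j}\Sigma$. At $y_j$ we have $d(\sigma_--\sigma_+)=2n_j\,d\varrho$ and $\operatorname{Hess}\sigma_\pm=0$. So $\sigma_--\sigma_+-2n_j\varrho$ has a critical point there, with Hessian $-2n_j\operatorname{Hess}\varrho$. Restrict this function to $\Sigma$, and note that $Y_a$ is the coordinate vector $\partial_{z^a}$ of $\Sigma$. ∎

Accordingly, we shall use the Jacobi equation of the broken ray in the form
$$\ddot{\mathbf Z}+\Big(K+\sum_jB_j\delta_{r_j}\Big)\mathbf Z=0. \tag{2.7}$$

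## 3. Construction of a waveguide

Throughout this section $s\le s_d+1/8$, and $\mu=N^{C_*}$ with $C_*$ a large absolute constant. The exponents $C$ in this section do not depend on $C_*$.

### 3.1. Waves focusing at the boundary

Fix a small smooth solution $\bar v$, defined for small $t\ge0$, and extend it as a smooth function near $(0,x_*)$. Use boundary normal coordinates $y=(y',\varrho)$, $y'=(t,x')$, centered at $x_*$ and orthonormal there, with $\partial_{x_1}=e$. Let
$$\mathcal Z=\{\zeta=(\tau,\omega)\in\mathbb R\times\mathbb R^{d-1}:\ 1<\tau<2,\ |\omega|<\tau/10\}.$$
For $\zeta\in\mathcal Z$, the eikonal equation of $g(\bar v)$ has two local solutions $\varphi_\pm$ equal to $y'\cdot\zeta$ on $\Sigma$. On $\Sigma$ they satisfy $\partial_\varrho\varphi_\pm=\pm\xi$, with $\xi>0$. Let $\mathsf a_\pm$ be amplitudes solving the first three transport equations of $\mathcal P_{\bar v}$, with $\mathsf a_\pm=\pm(2i\xi)^{-1}$ on $\Sigma$. For $q\in\Sigma$ and real $k\in C_0^\infty(\mathcal Z)$, set
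$$\Gamma(y)=\mu^{-1}\operatorname{Re}\sum_\pm\int e^{i\mu(\varphi_\pm(y,\zeta)-q'\cdot\zeta)}\,\mathsf a_\pm\,k(\zeta)\,d\zeta .$$
Then $\Gamma=0$ on $\Sigma$, and $\partial_{\mathsf n}\Gamma(q)=\int k+O(|k|/\mu)$.

We take $k$ in a fixed space $\mathcal K$, with norm $|k|$. If $d=2$, this space is spanned by one function of integral $1$. If $d=3$, it is spanned by three functions dual to the linearly independent functions $(\omega_2/(\tau+\omega_1))^i$, $i=0,1,2$.

Suppose that $y$ and $q$ lie within $O(T)$ of $(0,x_*)$, with $T$ small. The $\zeta$-gradient of the phase is $O(|y-q|)$, together with all its $\zeta$-derivatives. It is comparable to $|y-q|$ outside the cone $q+\mathcal C$, where
$$\mathcal C=\{|x'|+|t|/2\le|\varrho|\le2|t|\}.$$
Inside this cone, the Hessian in $\omega$ is nondegenerate, of size $|y-q|$. Stationary and non-stationary phase therefore give
$$|\partial^\alpha\Gamma|\lesssim|k|\,\mu^{|\alpha|-1}\langle\mu|y-q|\rangle^{-\nu},\quad\text{with any exponent in place of $\nu$ outside }q+\mathcal C. \tag{3.1}$$
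The mixed Hessian in $(x,\zeta)$ is nondegenerate. Hence, at each time, $\|\partial^\alpha\Gamma\|_{L^2}\lesssim|k|\mu^{|\alpha|-1-d/2}$ and $\|\partial^\alpha\mathcal P_{\bar v}\Gamma\|_{L^2}\lesssim|k|\mu^{|\alpha|-3-d/2}$.

**Lemma 3.1.** *Let $T$ be small and $N$ large. Take at most $N^2$ points $q_j=(t_j,x_j)\in\Sigma$, with $N^{-2}\le t_j\le T$ and $|x_j-x_*|\le2T$, and take $k_j\in\mathcal K$ with $|k_j|\le N^3$. Let $\Gamma_j$ be the corresponding waves.*

*There is a smooth solution $v=\bar v+v'$ on $[0,T]$, with $v'$ supported in $|x-x_*|\lesssim T$ and with the data of $v'$ in $C_0^\infty(\Omega)$. Up to any order fixed in advance, it satisfies*
$$\|\partial^\alpha v'\|_{L^\infty L^2}\le N^C\mu^{|\alpha|-1-d/2},\quad |\partial^\alpha v'|\le N^C\mu^{|\alpha|-1},\quad\|\partial v'\|_{L^1L^\infty}\le N^C\mu^{-1/2}. \tag{3.2}$$
*Moreover $\phi=v'-\sum\Gamma_j$ satisfies*
$$|\partial\phi|\le N^C\mu^{-1/2},\qquad\text{and, if }d=3,\quad\|\partial^2\phi\|_{L^1L^\infty}\le N^C\mu^{-1/5}. \tag{3.3}$$
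*The solution depends continuously in $C^2$ on the points $q_j$.*

*Proof.* Cut off $\sum\Gamma_j$ outside $|x-x_*|\le6T$, and also in a $\mu^{-1}$-neighborhood of $\{0\}\times\partial\Omega$. By (3.1) this changes it by $O(\mu^{-\infty})$. Call the result $\Gamma$.

We apply Proposition 2.1 to $u_a=\bar v+\Gamma$, with $\Lambda=\mu$, a fixed large $m$, and
$$b(t)=C+N^C\sum_j\langle\mu(t-t_j)\rangle^{-\nu}.$$
We have $\mathcal P(u_a)=\mathcal P_{\bar v}\Gamma+\partial_\alpha\partial_\beta(Q^{\alpha\beta}\Gamma^2)$, with $Q$ a smooth function of $(\bar v,\Gamma)$. Bounding one factor $\Gamma$ in $L^2$ and the other in $L^\infty$ gives
$$\mathcal E\le N^C\mu^{-1-d/2-\nu}=N^C\mu^{-d-1/2}.$$
This is admissible when $C_*$ is large. Then (2.1) and Sobolev embedding give (3.2) and (3.3). Continuity follows from uniqueness and these uniform bounds. ∎

By interpolation in (3.2), $(v',\partial_tv')$ tends to zero in $H^s\times H^{s-1}$ as $N\to\infty$, uniformly in time.

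### 3.2. An almost gliding ray

We first choose the background $\bar v$, arbitrarily small in $L^\infty$ and in $H^s\times H^{s-1}$, so that
$$\operatorname{Hess}\varrho(L_*,L_*)<0\quad\text{at }(0,x_*). \tag{3.4}$$
To do so, apply Lemma 3.1 with zero background and the single point $(T/2,x_*)$. By (2.5) and (H), a suitable fixed value of $\int k$ makes the Hessian negative there. Fix a large $N$, shift time by $T/2$, and call the solution $\bar v$.

If $\Omega$ is bounded, we may instead take $\bar v=0$. Indeed, $\partial\Omega$ has a strictly convex point. The tangent directions near that point fill an open subset of the sphere, on which $h(L,L)$ cannot vanish identically.

From now on $\bar v$ is fixed, $T$ is a new and smaller time, and $N$ is a new parameter.

Describe a null vector of $g(\bar v)$ leaving $\Sigma$ by its normal component $n$ and by $\pi$, where $\pi$ consists of the base point, the tangential direction and the time component. Along the geodesic, $\varrho=r(n+r\Psi(r,\pi,n))$, with $\Psi$ smooth and negative by (3.4). By the implicit function theorem, the geodesic returns to $\Sigma$ at $r=n\,\ell(\pi,n)$, with $\ell$ smooth and positive. The return map has the form
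$$(\pi,n)\mapsto\big(\pi+n\Psi_1(\pi,n),\ n+n^2\Psi_2(\pi,n)\big), \tag{3.5}$$
with $\Psi_1,\Psi_2$ smooth. For $n\sim1/N$, this map is $\mathrm{Id}+O(1/N)$ in $C^1$, in the variables $(\pi,Nn)$. Hence its first $O(TN)$ iterates are uniformly Lipschitz in these variables.

The *reference ray* starts at $(0,x_*+N^{-2}\mathsf n)$ with spatial velocity $e$. We stop it at a time $T_N\in[T/2,T]$ halfway between two reflections. It has $J\sim N$ reflections $\bar y_j$, at parameters $\bar r_j$, with
$$n_j\sim1/N,\qquad\ell_j:=\bar r_{j+1}-\bar r_j\sim1/N .$$
Apart from the two end segments, $\ell_{j+1}/\ell_j=1+O(1/N)$. The tangent stays within $O(T)$ of $L_*$.

### 3.3. Prescribing the Jacobi fields

**Proposition 3.2.** *Let $Z:[0,\bar r_{J+1}]\to\mathbb C$ be continuous and affine between the $\bar r_j$, with*
$$\operatorname{Im}(\overline Z\dot Z)=1,\qquad|Z|\lesssim N^{-1/2}.$$
*For large $N$, there are a solution $v$ as in Lemma 3.1 and a broken ray $\gamma$ of $g(v)$ on $0\le t\le T_N$, with the following properties.*

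*The ray has $J$ reflections. Their parameters, positions and tangents are within $N^{-10}$ of those of the reference ray. The solution of (2.7) with initial values $Z(0)I$ and $\dot Z(0)I$ satisfies*
$$\mathbf Z(r)=Z(\iota(r))I+O(N^{-1}),\qquad\dot{\mathbf Z}=O(N^C),$$
*where $\iota$ is piecewise affine with $\iota(r_j)=\bar r_j$.*

*Proof.* The hypotheses give $|\dot Z|\lesssim N^{1/2}$ and $|Z|\sim N^{-1/2}$. Since the Wronskian is constant,
$$\ddot Z+\sum f_j\delta_{\bar r_j}Z=0$$
with *real* numbers $f_j=O(N)$. We shall turn the $j$-th reflection into the lens $f_jI$.

*Step 1: choice of $k_j$.* Work at $\bar y_j$, with $n=n_j$ and $L_\pm=L^0(1,\cos\theta\,e'\pm\sin\theta\,\mathsf n)$. Use the frame $E_1^\pm=\pm\cos\theta\,\mathsf n-\sin\theta\,e'$. If $d=3$, complete it by a spatial vector $E_2$ tangent to $\partial\Omega$. Changing the frame by a rotation, or by multiples of $L$, only conjugates $K$ and $B_j$, and leaves the target $f_jI$ unchanged.

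On the tangent space at $\bar y_j$, let
$$\Theta(Y)=\operatorname{Re}\int e^{i\zeta\cdot Y'}\,\xi^{-1}\sin(\xi Y^\varrho)\,k(\zeta)\,d\zeta .$$
This is the leading part of $\mu\Gamma(\bar y_j+Y/\mu)$. It decays rapidly outside $\mathcal C$. Define a symmetric matrix $\mathcal T(k)$ by
$$\operatorname{tr}\mathcal T(k)=\Big(n\sum_ah(Y_a,Y_a)+(X_--X_+)\varrho\Big)\int k$$
and, if $d=3$, by
$$\mathcal T_{a2}(k)=n\,h(Y_a,Y_2)\int k+\int_{\mathbb R}\mathsf K_{a2}[\Theta](rL_\pm)\,dr,\qquad a=1,2 .$$
Here $\pm=\operatorname{sgn}r$, and (2.3) is evaluated with the frozen values $h$, $L_\pm$, $E^\pm$.

Put $h_j=h(L^\top,L^\top)$, so that $|h_j|\sim1$. Since $nY_1=-L^\top+O(n)$, we have
$$\operatorname{tr}\mathcal T(k)=n^{-1}(h_j+O(n))\int k .$$

Now let $d=3$. The last three terms of (2.3) are derivatives along the ray, and $\partial\Theta(0)=(\int k)\,d\varrho$. So these terms integrate to bounded multiples of $\int k$. Therefore $\mathcal T_{a2}=O(1)\int k+I_a$, where
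$$I_a=\frac12\int h(L_\pm,L_\pm)\,\Theta_{E_a^\pm E_2}(rL_\pm)\,dr .$$
We expand in $n$, using that $\Theta$ is odd in $Y^\varrho$. For $w\neq0$, the Fourier transforms $\int\operatorname{sgn}(r)e^{irw}dr$ and $\int|r|e^{irw}dr$ equal $2i/w$ and $-2/w^2$. This gives
$$I_1=-h_j\int\frac{\zeta\cdot E_2}{\zeta\cdot L^\top}\,k+O(n|k|),\qquad \frac{I_2}{n}=h_j\int\Big(\frac{\zeta\cdot E_2}{\zeta\cdot L^\top}\Big)^2k+O(n|k|).$$
The quotient in these integrals is $\omega_2/(\tau+\omega_1)+O(T)$. By the choice of $\mathcal K$, the map $k\mapsto(\int k,I_1,I_2/n)$ is uniformly invertible.

In both dimensions we can therefore find $k_j$, with $|k_j|\le N^3$, such that
$$\bar B_j+\mathcal T(k_j)=f_jI. \tag{3.6}$$
Here $\bar B_j=O(N)$ is the lens matrix of the reference ray.

*Step 2: choice of $q_j$.* The waves deflect the ray, so we must arrange that it passes through their foci. Let each $q_j$ range over the closed ball of radius $\mu^{-1/3}$ about $\bar y_j$ in $\Sigma$. Let $v$ be given by Lemma 3.1, and let $\gamma$ be its ray with the initial point and spatial velocity of the reference ray.

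The Hamiltonian vector fields of $g(v)$ and $g(\bar v)$ differ by $O(|v'|+|\partial v'|)$. By (3.2), each segment of $\gamma$ is $N^C\mu^{-1/2}$-close in $C^1$ to a geodesic of $g(\bar v)$. Along the latter, $\varrho$ is uniformly concave, with end slopes of size $1/N$. So successive reflections of $\gamma$ follow (3.5) up to errors $N^C\mu^{-1/2}$.

By the Lipschitz bound on the iterates, all reflection data of $\gamma$ are within $N^C\mu^{-1/2}$ of the reference ones. Thus $(q_j)\mapsto(y_j)$ maps the product of balls continuously into itself. By Brouwer's theorem we may assume that $q_j=y_j$ for all $j$.

*Step 3: the Jacobi equation.* We claim that, as measures in $r$,
$$K+\sum_j(B_j-f_jI)\delta_{r_j}=K^\flat+\dot G, \tag{3.7}$$
where
$$|K^\flat|\lesssim1,\qquad G(0)=0,\qquad|G|\le N^C,\qquad\|G\|_{L^1}\le N^C\mu^{-1/5}.$$
Bounded terms may be put in $K^\flat$. Terms of total mass $N^C\mu^{-1/5}$, such as $|\partial v'|^2$, may be put in $\dot G$.

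Along $\gamma$ we have $|\dot\varrho|\lesssim1/N$, so the ray avoids the cones $y_j+\mathcal C$ except at their vertices. By (3.1) and (3.3),
$$\partial_{\mathsf n}v'(y_j)=\int k_j+O(N^C\mu^{-1/2}).$$

Consider the trace first. By (2.4), on each segment,
$$\operatorname{tr}K=\frac d{dr}(Xv')+O(1+|\partial v'|^2).$$
The function $Xv'$ is $O(N^C)$, and it is $O(N^C\mu^{-1/2})$ in $L^1$ and at $r=0$. It jumps by $(X_+-X_-)v'$ at $r_j$. By (2.5), (2.6) and (3.6), this jump equals $\operatorname{tr}(B_j-f_jI)$ up to $O(N^C\mu^{-1/2})$. This proves the trace of (3.7), which is all we need if $d=2$.

If $d=3$, we also have
$$K=\sum_j\mathsf K[\Gamma_j]+O(1+|\partial v'|^2+|\partial^2\phi|),$$
and $\partial^2\phi$ is acceptable by (3.3). By (3.1), $\mathsf K[\Gamma_j]$ is $O(\mu^{-\infty})$ on $\gamma$ unless $|r-r_j|\le\mu^{-9/10}$. On that interval, replace the ray by the broken line, the frame by that of Step 1, and the phases and amplitudes by their leading Taylor terms. This turns $\mathsf K[\Gamma_j]$ into $\mu\,\mathsf K[\Theta](\mu(r-r_j)L_\pm)$, with an $L^1$ error $O(N^C\mu^{-3/10})$.

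The last function differs from its integral times $\delta_{r_j}$ by the derivative of a function that is $O(N^C\langle\mu(r-r_j)\rangle^{-2})$. By (3.6), the point masses cancel up to acceptable errors in the entries $(1,2)$ and $(2,2)$. Together with the trace, this proves (3.7).

Now set $\mathbf Y=\dot{\mathbf Z}+G\mathbf Z$. Equation (2.7) becomes
$$\dot{\mathbf Z}=\mathbf Y-G\mathbf Z,\qquad\dot{\mathbf Y}=-\Big(K^\flat+\sum f_j\delta_{r_j}\Big)\mathbf Z+G(\mathbf Y-G\mathbf Z).$$
The scalar equation for $Z$ has Green function $\operatorname{Im}(Z(r)\overline{Z(r')})=O(1/N)$. Adding $K^\flat$ therefore changes the solution by $O(N^{-3/2})$, and leaves the propagator $O(N^C)$. The terms containing $G$, and the change of parameter $\iota$, are perturbations of size $N^C\mu^{-1/5}$ in $L^1$. Gronwall's lemma concludes the proof when $C_*$ is large. ∎

We now fix $C_*$. From here on, $\mu$ is just one of the powers $N^C$.

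## 4. The profile equation

Let $v$ and $\gamma$ be given by Proposition 3.2. By (2.2),
$$|\det g(v)|^{-1/2}\,\mathcal P_v=2\partial_r\partial_\sigma-\Delta_z-K(z,z)\partial_\sigma^2+\beta(r)\partial_\sigma+O_{-1}, \tag{4.1}$$
where $|\beta|\lesssim|\partial v|$ and the determinant is the Cartesian one. Put
$$\psi(r)=\exp\Big(-\frac12\int_0^r\beta\Big),\qquad c(r)=-\tfrac12\psi\,g'(v)(L,L),\qquad\mathcal L=\tfrac12\big(\partial_\sigma^{-1}\Delta_z+K(z,z)\partial_\sigma\big).$$
By (3.2) and (H), $\psi\sim1$ and $|c|\sim1$. The function $c$ has constant sign, and it varies by $O(1/N)$ from one segment to the next.

Let $\Pi=1-\chi(D_\sigma/\varkappa)$, where $\varkappa$ is small and $\chi\in C_0^\infty(\mathbb R)$ is real, even and equal to $1$ on $[-1,1]$. We look for a real function $U(r,\sigma,z)$, $(\sigma,z)\in\mathbb R^d$, such that
$$\begin{gathered}(\partial_r-\mathcal L)U+(-1)^jc\,\Pi(U\partial_\sigma U)=0\qquad(r_j<r<r_{j+1}),\\ U(r_j+0,\sigma,z)=U\big(r_j-0,\ \sigma+\tfrac12B_j(z,z),\ z\big).\end{gathered} \tag{4.2}$$

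### 4.1. The linear flow

The vector fields
$$\partial_\sigma,\qquad\partial_{z_a},\qquad z_a\partial_\sigma,\qquad S=2\sigma\partial_\sigma+z\cdot\partial_z$$
span a Lie algebra. Let $\|f\|_{\mathcal H^m}^2$ be the sum of $\|\mathsf Xf\|_{L^2}^2$ over all words $\mathsf X$ of length at most $m$ in these fields. Then $\mathcal H^m\subset H^m(\mathbb R^d)$. Multipliers in $D_\sigma$ commute with all the fields except $S$, which acts on their symbols by the generator of dilations. In particular, $\Pi$ is uniformly bounded on $\mathcal H^m$. Also, $\partial_\sigma^{-1}$ has norm $O(\varkappa^{-1})$ on functions with $\sigma$-frequencies of modulus at least $\varkappa$.

After a Fourier transform in $\sigma$, the linear part of (4.2) is a Schrödinger equation in $z$ with a quadratic potential. Its propagator is therefore given by the metaplectic representation [Fo, Ch. 4], rescaled according to the frequency and conjugated for negative frequencies. It is unitary on $L^2$, preserves real functions, and commutes with $\partial_\sigma$ and $S$. A direct computation shows that $\mathsf z\cdot\partial_z+\dot{\mathsf z}\cdot z\,\partial_\sigma$ commutes with the linear equation and with the jumps whenever $\mathsf z$ solves (2.7). So the underlying symplectic flow is that of (2.7).

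Assume that $Z(0)>0$. Factor the symplectic matrix of $\mathbf Z$ as
$$\begin{pmatrix}\operatorname{Re}\mathbf Z&\operatorname{Im}\mathbf Z\\ \operatorname{Re}\dot{\mathbf Z}&\operatorname{Im}\dot{\mathbf Z}\end{pmatrix}=\begin{pmatrix}I&0\\ *&I\end{pmatrix}\begin{pmatrix}|\mathbf Z|&0\\0&|\mathbf Z|^{-1}\end{pmatrix}\begin{pmatrix}\operatorname{Re}\mathbf u&\operatorname{Im}\mathbf u\\-\operatorname{Im}\mathbf u&\operatorname{Re}\mathbf u\end{pmatrix},$$
where $|\mathbf Z|=(\mathbf Z\mathbf Z^*)^{1/2}$ is real and $\mathbf u=|\mathbf Z|^{-1}\mathbf Z$ is unitary. Solutions of the linear problem are then $\mathcal M(r)f$, with
$$\mathcal M(r)f=(\det|\mathbf Z|)^{-1/2}\,(\mathcal R(r)f)\big(\sigma+Q_r(z),\ |\mathbf Z|^{-1}z\big). \tag{4.3}$$
Here $Q_r$ is a real quadratic form, and $\mathcal R(r)$ is the continuous lift of $\mathbf u(r)$ to the double cover of $\mathrm U(d-1)$, with $\mathcal R(0)=\mathrm{Id}$.

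This compact group acts orthogonally on the span of the $\partial_{z_a}$ and $z_a\partial_\sigma$. So it acts on $\mathcal H^m$ by isometries, and strongly continuously. The norm of $\mathcal M(r)$ on $\mathcal H^m$ is $O(N^C)$.

The change of variables in (4.3) commutes with the nonlinearity. Hence $U=\mathfrak a\,\mathcal MV$, with $\mathfrak a$ a real constant, solves (4.2) if and only if
$$\partial_rV+\mathfrak a\,b_0(r)\,\Pi\,\mathcal N_{\mathcal R(r)}(V)=0, \tag{4.4}$$
where
$$\mathcal N_{\mathcal R}(V)=\mathcal R^{-1}(\mathcal RV\,\partial_\sigma\mathcal RV),\qquad b_0=(-1)^jc\,(\det|\mathbf Z|)^{-1/2}.$$

### 4.2. Choice of the lenses

We want $\mathcal R$ to stay close to the identity, and the alternating signs in $b_0$ not to cancel.

**Lemma 4.1.** *Let $R$ be a large integer, and let $N$ be large in terms of $R$. One can choose $Z$ in Proposition 3.2 so that $I_0=\int b_0\,dr$ has the following properties, with constants independent of $R$.*

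1. *$|I_0|\sim\int|b_0|\,dr\sim R^{-\nu}N^{\nu/2}$.*
2. *For all $r$, $-o(1)\le I_0^{-1}\int_0^rb_0\le1+o(1)$ as $N\to\infty$.*
3. *$\mathcal R(r)$ is within $O(1/R)$ of the identity in the group, except on a set where the integral of $|b_0|$ is $O(|I_0|\log R/R)$.*

*Proof.* Write $Z(\bar r_j)=\rho_je^{i\vartheta_j}$, with $0<\vartheta_{j+1}-\vartheta_j<\pi$. The only constraint is
$$\rho_j\rho_{j+1}\sin(\vartheta_{j+1}-\vartheta_j)=\ell_j. \tag{4.5}$$
Put $\rho=RN^{-1/2}$, and start with $\rho_0=\rho$, $\vartheta_0=0$. We proceed by blocks of $4R+8$ segments. Each block starts at a node with $\rho_j\sim\rho$ and $\vartheta_j\in4\pi\mathbb Z$. The last block may be incomplete.

At the next $4R$ nodes, set $\rho_j=\rho$ if $j\equiv0,1$ modulo $4$, and $\rho_j=16\rho$ otherwise. Take the small solution $\vartheta_{j+1}-\vartheta_j=O(R^{-2})$ of (4.5). On these segments, $\arg Z\in4\pi\mathbb Z+O(1/R)$. The path $e^{i\vartheta}I$, $0\le\vartheta\le4\pi$, lifts to a closed loop in the double cover. So $\mathcal R$ is within $O(1/R)$ of the identity there.

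At the last eight nodes, let $\vartheta_j$ run through the next eight multiples of $\pi/2$, and define $\rho_j$ by (4.5). These moduli are alternately comparable to $\rho/R^2$ and to $\rho$. The block therefore ends as required. On each of these eight segments, $|Z|\gtrsim\rho(x+R^{-2})$, where $x\in[0,1]$ is the relative distance from the smaller end. Thus the integral of $|Z|^{-\nu}$ over them is $O(N^{-1}\rho^{-\nu}\log R)$.

It remains to sum over the first $4R$ segments. We have $(\det|\mathbf Z|)^{-1/2}=(1+o(1))|Z|^{-\nu}$. Apart from the first group of the block and the ends of the ray, each group of four segments contributes to $\int b_0$ the amount
$$c\,\ell_j\rho^{-\nu}\Big(1-2\int_0^1(1+15x)^{-\nu}dx+16^{-\nu}+O(R^{-2})+o(1)\Big).$$
Since $\nu\ge1/2$, the integral is at most $2/5$, and the bracket is at least $1/5$.

So every block except the first and the last contributes an amount of size $RN^{-1}\rho^{-\nu}$, always with the same sign. The integral of $|b_0|$ over any block is at most of that size. There are $\sim N/R$ blocks, and the three assertions follow. ∎

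### 4.3. Comparison with Burgers' equation

Fix $V_0\in\partial_\sigma C_0^\infty(\mathbb R^d)$, with $|\partial_\sigma V_0|\le1$ everywhere and $\partial_\sigma V_0=-1$ on a non-empty open set. The solution of
$$\partial_\tau W+W\partial_\sigma W=0,\qquad W(0)=V_0,$$
is smooth and compactly supported for $|\tau|<1$. Its $L^2$ norm is constant, while
$$\|\partial_\sigma W(\tau)\|_{L^2}^2=\int\frac{(\partial_\sigma V_0)^2}{1+\tau\,\partial_\sigma V_0}\longrightarrow\infty\qquad(\tau\to1). \tag{4.6}$$

**Proposition 4.2.** *Fix a large integer $m$ and $\tau_1\in(1/2,1)$. Take $R$ large and $\varkappa$ small in terms of $\tau_1$, and $N$ large in terms of $R$. Let $\mathfrak a=\tau_1/I_0$.*

*Then (4.2) has a real solution $U$, smooth on each closed segment, whose $\sigma$-frequencies have modulus at least $\varkappa$. With constants depending only on $V_0$, it satisfies*
$$\begin{gathered}\sum_{i\le3}\|\partial_\sigma^iU(0)\|_{L^2}+\|U(r_{J+1})\|_{L^2}\lesssim|\mathfrak a|,\\ \|\partial_\sigma U(r_{J+1})\|_{L^2}\ge\tfrac12|\mathfrak a|\,\|\partial_\sigma W(\tau_1)\|_{L^2}.\end{gathered} \tag{4.7}$$
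*Moreover, uniformly in $r$, for $0\le l\le m$, and for $n,i\ge0$ with $1\le n+i\le m$,*
$$\|\partial_\sigma^lU\|_{L^\infty}\le C(R,\tau_1),\qquad\|\partial_\sigma^{-n}\partial_r^iU\|_{\mathcal H^m}\le N^C\varkappa^{1-n-i}. \tag{4.8}$$

*Proof.* We solve (4.4) with $V(0)=\Pi V_0$ in $\mathcal H=\mathcal H^{m'}$, where $m'=4m$.

The fields defining $\mathcal H$ are derivations, and their commutators with $\partial_\sigma$ are multiples of $\partial_\sigma$. We use Leibniz' rule and Sobolev embedding, and integrate by parts in the term of top order. Since $\mathcal R$ is an isometry, this gives, uniformly in $\mathcal R$,
$$|\langle\mathcal N_{\mathcal R}(f+f_1)-\mathcal N_{\mathcal R}(f),f_1\rangle_{\mathcal H}|\lesssim\big(\|f\|_{\mathcal H^{m'+1}}+\|f_1\|_{\mathcal H}\big)\|f_1\|_{\mathcal H}^2. \tag{4.9}$$
Next, Bernstein's inequality in $\sigma$ and the bound $\|f_1f_2\|_{L^2_zL^1_\sigma}\le\|f_1\|_{L^2}\|f_2\|_{L^\infty_zL^2_\sigma}$ give
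$$\|(1-\Pi)\partial_\sigma(f_1f_2)\|_{\mathcal H}\lesssim\varkappa^{3/2}\|f_1\|_{\mathcal H}\|f_2\|_{\mathcal H}. \tag{4.10}$$
These are the energy estimates needed for Friedrichs' method, with mollification in $\sigma$. So (4.4) has a local solution, which continues while its $\mathcal H$ norm is bounded. Higher regularity persists, because in each product of Leibniz' rule one factor carries at most about half of the derivatives.

Let $\tau(r)=\mathfrak a\int_0^rb_0$ and $f_1=V-W(\tau(r))$. By Lemma 4.1, $\tau$ stays in a fixed compact subinterval of $(-1,1)$, it ends at $\tau_1$, and $\int|\mathfrak ab_0|\lesssim1$. As long as $\|f_1\|_{\mathcal H}\le1$, (4.9) and (4.10) give
$$\frac d{dr}\|f_1\|_{\mathcal H}\le C(\tau_1)|\mathfrak ab_0|\Big(\|f_1\|_{\mathcal H}+\varkappa^{3/2}+\|\mathcal N_{\mathcal R(r)}(W)-W\partial_\sigma W\|_{\mathcal H}\Big).$$
The last norm is bounded. By strong continuity, it tends to zero as $\mathcal R\to\mathrm{Id}$, uniformly in $\tau$. Also $\|f_1(0)\|_{\mathcal H}\to0$ as $\varkappa\to0$. By Lemma 4.1(3) and Gronwall's lemma, $V$ exists up to $r_{J+1}$, and $\|f_1\|_{\mathcal H}$ is as small as we wish.

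Since $\mathcal M$ is unitary and commutes with $\partial_\sigma$, this proves (4.7). The first bound in (4.8) follows from (4.3), because $|\mathfrak a||Z|^{-\nu}\le C(R)$.

Finally, $\partial_\sigma^{-1}\mathcal N_{\mathcal R}(V)=\frac12\mathcal R^{-1}((\mathcal RV)^2)$. Integrating (4.4) then shows that $\partial_\sigma^{-1}V$ is bounded in $\mathcal H$, which gives the second bound in (4.8) for $i=0$. The operator $\partial_\sigma\mathcal L$ is quadratic in our vector fields. So (4.2) gives $\partial_rU=O(N^C)$. Differentiating (4.2), each further $\partial_r$ or $\partial_\sigma^{-1}$ costs at most $N^C\varkappa^{-1}$. ∎

## 5. Norm inflation

We take $\varkappa=\lambda^{-1/5}$, where $\lambda$ is at least a large absolute power of $N$. A function is called *moderate* if its derivatives up to a fixed, sufficiently high order are $O(N^C)$.

### 5.1. The pulse

By (3.2), $v$ is moderate. We extend it as a moderate function beyond $[0,T_N]\times\overline\Omega$. The Fermi coordinates and their inverses are then moderate on tubes of radius $N^{-C}$ around the segments.

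The frame remains uniformly bounded. Indeed, parallel transport along one segment is $I+O(1/N)$, and reflections are Euclidean isometries. Shrinking the tubes, we may thus assume that $d\sigma$ and $dz$ are uniformly bounded on them.

Formulas (2.2) and (4.1) are preserved by changes of coordinates
$$r\mapsto r+O_1,\qquad z\mapsto z+O_2,\qquad\sigma\mapsto\sigma+O_3 .$$
We make such changes, cut off in $r$ near the ends of each segment. They are moderate because $n_j\sim1/N$. In view of Lemma 2.2, we can arrange the following.

- The $j$-th tube is $r_j\le r\le r_{j+1}$. Its ends lie in $\Sigma$, except for the first and last ends, which lie in $\{t=0\}$ and $\{t=T_N\}$.
- On $\Sigma$ near $y_j$ we have exactly $z_+=z_-$ and $\sigma_+=\sigma_--\frac12B_j(z_-,z_-)$.

Choose moderate cut-offs $\chi_j$, supported in the tubes and equal to $1$ near $\gamma$, with $\chi_j=\chi_{j-1}$ on $\Sigma$ near $y_j$. Set
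$$w=\sum_{j=0}^Jw_j,\qquad w_j=(-1)^j\lambda^{-1}\psi(r)\,\chi_j\,U(r,\lambda\sigma,\lambda^{1/2}z).$$
This function is smooth on $[0,T_N]\times\overline\Omega$, and its data belong to $C_0^\infty(\Omega)$. It vanishes on $\Sigma$, by the jump condition in (4.2).

Take $\Lambda=\lambda$ in the norms of Section 2.1. In the variables of $U$, the operator $\mathsf D$ is a moderate combination of $\partial_\sigma$, $\lambda^{-1/2}\partial_z$ and $\lambda^{-1}\partial_r$. Hence (4.8) gives
$$|\partial^\alpha w|\le C(R,\tau_1)\,\lambda^{|\alpha|-1},\qquad|\alpha|\le61. \tag{5.1}$$

**Lemma 5.1.** *For $u_a=v+w$, the quantity $\mathcal E$ of Proposition 2.1, with $m=60$, satisfies $\mathcal E\le N^C\lambda^{-s_d-3/10}$.*

*Proof.* The function $\lambda^{-1}f(r,\lambda\sigma,\lambda^{1/2}z)$ has $L^2$ norm $\lambda^{-s_d}\|f\|_{L^2}$. Call a term *acceptable* if it is a sum of moderate multiples of functions $F$ and $\partial F$ with
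$$\|\mathsf D^\alpha F\|_{L^2_{t,x}}\le N^C\lambda^{-s_d-3/10},\qquad|\alpha|\le60 .$$
We show that $\mathcal P(u_a)$ is acceptable.

We write the estimates for $\alpha=0$. The other cases are the same, since by (4.8) an extra $\partial_r$ costs $N^C\varkappa^{-1}\ll\lambda$. The estimates on a single tube are uniform in $r$, and $\{t=0\}$ meets only the first tube, so they also bound $F^0(0)$.

Since $\mathcal P(v)=0$,
$$\mathcal P(u_a)=\sum_j\Big[\mathcal P_vw_j+\tfrac12\partial_\alpha\partial_\beta\big(A''(v)^{\alpha\beta}w_j^2\big)\Big]+\partial_\alpha\partial_\beta\Big(A''(v)^{\alpha\beta}\sum_jw_{j-1}w_j+O(w^3)\Big).$$

*Principal terms.* On $\gamma$ we have $|\det g|^{-1/2}A''(d\sigma,d\sigma)=-g'(L,L)$. Together with (4.1), this shows that the principal part of the $j$-th bracket is a moderate multiple of
$$\partial_\sigma\big[(\partial_r-\mathcal L)U+(-1)^jc\,U\partial_\sigma U\big]=(-1)^jc\,\partial_\sigma(1-\Pi)(U\partial_\sigma U),$$
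in the variables of $U$. It is acceptable by (4.10), since $\varkappa^{3/2}=\lambda^{-3/10}$.

*Linear errors.* Apply Taylor's formula to the coefficients in (4.1) and to $\chi_j$. The remaining linear terms are finitely many moderate multiples of $\lambda^{-\kappa/2}\mathsf MU$, where
$$\mathsf M=\sigma^az^b\partial_\sigma^p\partial_z^q\partial_r^i,\qquad p+|q|+i\le2,\qquad\kappa=2+2a+|b|-2p-|q|\ge1 .$$
We have $2\sigma\partial_\sigma^2=S\partial_\sigma-\sum_a(z_a\partial_\sigma)\partial_{z_a}$ and $\partial_\sigma^{-1}S\partial_\sigma=S-2$. Therefore
$$\partial_\sigma^{-1}\mathsf MU=\mathsf X\,\partial_\sigma^{-n}\partial_r^iU,\qquad n=2a+|b|-p+1=\kappa-1+p+|q|\ge0,$$
where $\mathsf X$ is a polynomial in the vector fields of Section 4.1. Since $n+i\le\kappa+1$, (4.8) gives
$$\lambda^{-\kappa/2}\|\partial_\sigma^{-1}\mathsf MU\|_{L^2}\le N^C(\lambda^{-1/2}\varkappa^{-1})^{\kappa}\le N^C\lambda^{-3/10}.$$
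So these terms are acceptable.

*Quadratic and cubic errors.* Each remaining quadratic term on a single tube has a derivative other than $\partial_\sigma$, or has fewer than two derivatives, or has a coefficient vanishing on $\gamma$. Keep one derivative outside. What remains is bounded by $N^C\lambda^{-1}|U|$ times
$$\lambda^{-1/2}\big(|z\partial_\sigma U|+|\partial_zU|\big)+\lambda^{-1}\big(|\sigma\partial_\sigma U|+|\partial_rU|+|U|\big).$$
By (4.8), its $L^2$ norm is at most $N^C\lambda^{-s_d-1/2}$. The cubic term is smaller still, since $|\partial(w^3)|\lesssim\lambda^{-1}|w|$.

*Incident and reflected pulses.* Only consecutive tubes meet, and they do so near $y_j$. There
$$\partial_{r_-}\sigma_+\sim g(L_-,L_+)=2n_j^2\sim N^{-2}.$$
We may therefore use $(\sigma_+,\sigma_-,z_-)$ as coordinates. Bound $w_{j-1}$ by its supremum in $r_-$, and $w_j$ by its supremum in $(r_+,z_+)$. These suprema are square integrable in the remaining variables, by (4.8) and Sobolev embedding. The integration in $\sigma_+$ gains a factor $\lambda^{-1/2}$, so that
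$$\|\partial(w_{j-1}w_j)\|_{L^2_{t,x}}\le N^C\lambda^{-s_d-1/2}.$$
Summing over the $O(N)$ tubes completes the proof. ∎

### 5.2. Proof of Theorem 1.1

Let $\epsilon>0$. Choose $\bar v$ as in Section 3.2, with its norms and its support much smaller than $\epsilon$, and then choose $T\ll\epsilon$. Let $\epsilon_1>0$ and $\tau_1<1$ be parameters, fixed below. Take $R$ as in Proposition 4.2, and define $\lambda$ by
$$|\mathfrak a|\,\lambda^{s-s_d}=\epsilon_1 .$$
Since $|\mathfrak a|\sim R^\nu N^{-\nu/2}$ and $\nu\geq1/2$, we have $\lambda\gtrsim N^{1/(4\delta)}$.

Only finitely many absolute exponents $C$ have appeared. So there is an absolute $\delta\in(0,1/8)$ such that all the powers $N^C$ are at most $\lambda^{1/200}$ for large $N$.

We apply Proposition 2.1 to $u_a=v+w$, with $b(t)=C\|\partial v(t)\|_{L^\infty}+C(R,\tau_1)$. Its hypotheses hold by (3.2), (5.1) and Lemma 5.1. We obtain a smooth solution $u=v+w+\phi$ on $[0,T_N]$, with the same data as $v+w$. For large $N$ it satisfies $|u|<\epsilon$, it has the required support, and
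$$\|\phi\|_{H^s}\lesssim\lambda^{s-s_d-0.28}\to0 .$$

On the initial and final time slices, $(\sigma,z)$ are coordinates with Jacobian comparable to $1$, and $|\nabla\sigma|\sim1$. For $i\le3$, the chain rule and (4.8) show that on these slices
$$\|\partial^iw\|_{L^2}\sim\lambda^{i-s_d}\big(\|\partial_\sigma^iU\|_{L^2}+O(N^C\lambda^{-1/2})\big).$$
The same holds with $\nabla w$ in place of $\partial w$ when $i=1$. The constants do not depend on $\epsilon_1$, $\tau_1$ or $R$, and the error is $o(|\mathfrak a|)$. By (4.7) and interpolation,
$$\|w(0)\|_{H^s}+\|\partial_tw(0)\|_{H^{s-1}}\lesssim\epsilon_1,$$
$$\|w(T_N)\|_{H^s}\gtrsim\frac{\|w(T_N)\|_{H^1}^s}{\|w(T_N)\|_{L^2}^{s-1}}\gtrsim\epsilon_1\|\partial_\sigma W(\tau_1)\|_{L^2}^s .$$
The solution $v$ is small in $H^s\times H^{s-1}$ at all times.

Choose $\epsilon_1$ so that the data of $u$ have norm less than $\epsilon$. Then use (4.6) to choose $\tau_1$ so that $\|u(T_N)\|_{H^s}>1/\epsilon$. If $\Omega$ is bounded we take $\bar v=0$, and the data belong to $C_0^\infty(\Omega)$. ∎

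## 6. Nonexistence of solutions

We prove Theorem 1.2. Choose disjoint balls $B(x_n,\rho_n)$, centered on $\partial\Omega$ and shrinking to a boundary point $x_\infty$. Let $\chi_n$ be supported in $B(x_n,\rho_n/2)$ and equal to $1$ on $B(x_n,\rho_n/4)$. Let $C_n$ be the norm of multiplication by $\chi_n$ on $H^s(\Omega)$.

Given $\epsilon>0$, let $u_n$ be the solution on $[0,T_n]$ provided by Theorem 1.1 at $x_n$, with parameter
$$\epsilon_n\le\min\big(\rho_n/10,\ 2^{-n}\epsilon,\ (nC_n)^{-1}\big).$$
Our data are the sum of the data of the $u_n$. The sum converges in $H^s\times H^{s-1}$, and has norm at most $\epsilon$.

Suppose that $u$ is a solution as in Theorem 1.2. Since $s>d/2$, it is continuous, so $p'(u)\in[1/2,2]$ near $(0,x_\infty)$. For large $n$, we compare $u$ with $u_n$ by the relative entropy method [Da]. In $\Omega\cap B(x_n,\rho_n)$, set
$$\Phi=p(u)-p(u_n),\qquad q=\int_0^t\nabla\Phi\,dt',\qquad\mathsf e=\tfrac12|q|^2+\int_{u_n}^u\big(p(\xi)-p(u_n)\big)d\xi .$$
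The data of $u$ and $u_n$ agree in this ball, so $\partial_t(u-u_n)=\operatorname{div}q$. It follows that
$$\partial_t\mathsf e=\operatorname{div}(\Phi q)+\big(\Phi-p'(u_n)(u-u_n)\big)\partial_tu_n .$$
The assumed regularity of $u$ justifies this identity.

The last term is $O_n(\mathsf e)$. The flux $\Phi q$ vanishes on $\partial\Omega$ and has modulus at most $3\mathsf e$. Integrating over $|x-x_n|\le\rho_n-3t$ and using Gronwall's lemma, we find that $u=u_n$ in this cone.

Hence $\chi_nu=u_n$ on $[0,T_n]$. Therefore $\|u(t)\|_{H^s}\ge n$ for almost every $t<T_n$ close to $T_n$. Since $T_n\to0$, this contradicts $u\in L^\infty(0,T;H^s)$. ∎

## 7. Appendix: proof of Proposition 2.1

Let $F=\mathcal P(u_a)$, $\phi_j=(\Lambda^{-1}\partial_t)^j\phi$ and $b_1(t)=\Lambda\|\phi\|_{m/2+1,\infty}$. We argue by continuity, on an interval where
$$b_1\le\eta\Lambda,\qquad\int b_1\,dt\le1. \tag{7.1}$$

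### 7.1. Energy estimates

The definition of $\mathcal E$ and Sobolev embedding in $t$ give
$$\Lambda^{-1}\int\|F\|_{m-1,2}\,dt+\Lambda^{-2}\sup_t\|F\|_{m-2,2}\lesssim\mathcal E .$$
At $t=0$ we have $\phi=\partial_t\phi=0$. Solving the equation successively for the higher time derivatives gives $\|\phi(0)\|_{m,2}\lesssim\mathcal E$. So (7.1) holds initially.

For $|\kappa|\le m-1$, the chain rule gives
$$\begin{gathered}A'(u)^{\alpha\beta}\,\mathsf D_\alpha\mathsf D_\beta\mathsf D^\kappa\phi=-\Lambda^{-2}\mathsf D^\kappa F+Q_\kappa,\\ \|Q_\kappa\|_{L^p}\lesssim\Lambda^{-1}(b+b_1)\|\phi\|_{|\kappa|+1,p}.\end{gathered} \tag{7.2}$$
Indeed, each term of $Q_\kappa$ contains at least two factors among the $\mathsf D^\alpha u_a$ with $\alpha\ne0$ and the $\mathsf D^\alpha\phi$. At least one factor is of the second kind, and at most one has order above $m/2+1$. We put the highest derivative of $\phi$ in $L^p$ and the other factors in $L^\infty$.

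The functions $\phi_j$ vanish on $\Sigma$. Write $A'(u)=A'(0)+O(\eta)$ in (7.2), and use elliptic regularity for the Dirichlet Laplacian, by induction on the number of spatial derivatives. For $\eta$ small, $2\le k\le m$ and $p\in\{2,12\}$, we get
$$\|\phi\|_{k,p}\lesssim\sum_{j\le k}\|\phi_j\|_{L^p}+\sum_{j<k}\|\Lambda^{-1}\nabla\phi_j\|_{L^p}+\Lambda^{-2}\|F\|_{k-2,p}. \tag{7.3}$$
The energy inequality with multiplier $\partial_t\phi_j$, and (7.2), give for $j\le m-1$
$$\|\mathsf D\phi_j(t)\|_{L^2}\lesssim\mathcal E+\int_0^t(b+b_1)\|\phi\|_{m,2}\,dt'. \tag{7.4}$$

To bound $\phi$ itself, we use duality. We have $\partial_\alpha\partial_\beta(\bar A^{\alpha\beta}\phi)=-F$, where $\bar A=\int_0^1A'(u_a+\theta\phi)\,d\theta$. Solve $\bar A^{\alpha\beta}\partial_\alpha\partial_\beta\Psi=0$ backwards, with Dirichlet condition and with data $(0,f)$ at time $t$, where $f\in C_0^\infty(\Omega)$. Since $\|\partial\bar A\|_{L^1L^\infty}\lesssim1$, we have $\|\Psi\|_{L^\infty L^2}+\|\partial\Psi\|_{L^\infty L^2}\lesssim\|f\|_{L^2}$. Integrating by parts, with $\phi=\Psi=0$ on $\Sigma$, we obtain
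$$\Big|\int_\Omega\bar A^{00}\phi(t)f\,dx\Big|=\Big|\iint F\Psi\Big|\lesssim\mathcal E\|f\|_{L^2}.$$
Thus $\|\phi(t)\|_{L^2}\lesssim\mathcal E$. Together with (7.3), (7.4) and Gronwall's lemma, this proves the first bound in (2.1).

If $d=2$, the second bound in (2.1) follows by Sobolev embedding, since $s_2-0.73>1$.

### 7.2. A Strichartz estimate

Let $d=3$. We use the following consequence of Tataru's estimates with a loss of $1/(3p)$ derivatives [Ta]. Suppose that the matrix $\mathsf G$ on $[0,1]\times\mathbb R^3$ is uniformly close to the Minkowski matrix and has Lipschitz constant at most $1$. Let $1/p+1/r=1/2$ and $p>7/3$. Then
$$\|f\|_{L^pL^r}\lesssim\|f\|_{L^\infty L^2}+\|\partial f\|_{L^\infty L^2}+\|\mathsf G^{\alpha\beta}\partial_\alpha\partial_\beta f\|_{L^1L^2}.$$
We take $(p,r)=(12/5,12)$. By scaling and summation over short time intervals, a Lipschitz constant $M_1\ge1$ costs at most a factor $M_1$.

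Localize in space, and use boundary normal coordinates near $\partial\Omega$. Since $u_a=0$ on $\Sigma$, the mixed normal and tangential entries of $A'(u_a)$ vanish on $\Sigma$. Extend these entries oddly and the other entries evenly. The resulting matrix is Lipschitz, with constant $O(\Lambda^{1/200})$.

Apply the estimate to the odd extension of $\phi_j$. Replacing $A'(u)$ by $A'(u_a)$ in (7.2) adds an error $O(\Lambda^{-1}b_1\|\phi\|_{m,2})$ in $L^2$, for $j\le m-2$. Hence
$$\|\phi_j\|_{L^1L^{12}}\lesssim\Lambda^{1+1/200}\mathcal E,\qquad j\le m/2+2 .$$
For these $j$, Sobolev embedding gives $\|\phi_j\|_{26,12}\lesssim\Lambda^{5/4}\mathcal E$. Interpolating between the two bounds, we get
$$\|\Lambda^{-1}\nabla\phi_j\|_{L^1L^{12}}\lesssim\Lambda^{1.02}\mathcal E .$$
Now use (7.3) with $p=12$ and $k=m/2+2$, and then the embedding $W^{1,12}\subset L^\infty$, which costs $\Lambda^{1/4}$. This gives
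$$\int\|\phi\|_{m/2+1,\infty}\,dt\lesssim\Lambda^{1.27}\mathcal E,$$
which is the second bound in (2.1).

In both dimensions, (2.1) and the assumption on $\mathcal E$ give $\int b_1\lesssim\Lambda^{-0.01}$ and $b_1=o(\Lambda)$. This improves (7.1). The solution therefore extends to $[0,T]$. ∎

## 8. Index of notations

- $s_d=(d+5)/4$, $\nu=(d-1)/2$, $h=g'(0)$: Section 1.
- $\mathcal P$, $\mathcal P_v$: the equation and its linearization. $\mathcal E$: the size of a residual. Section 2.
- $(r,\sigma,z)$, $K$, $B_j$: null coordinates, curvature and lens matrices. Section 2.2.
- $N$: order of the number of reflections. $\mu$: frequency of the focusing waves $\Gamma_j$. Section 3.
- $Z$, $\mathbf Z$: the prescribed and the actual Jacobi fields. Proposition 3.2.
- $U$, $V$, $W$: the profile, its pull-back by the linear flow, and the Burgers solution. Section 4.
- $\lambda$: frequency of the pulse. $\varkappa=\lambda^{-1/5}$: the low frequency cut-off. Section 5.
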